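\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\title{Bogoliubov Theory in the Gross-Pitaevskii Limit\\ up to the Binding Threshold}
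\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on the unit torus in the Gross-Pitaevskii regime, for interactions with an attractive part. We prove Bogoliubov's formulas for the ground state energy and the excited eigenvalues, with error $O(N^{-1/2})$, whenever the attraction is strictly below the strength at which clusters of particles bind. The formulas fail if some cluster has a bound state of negative or zero energy. If only sufficiently large clusters bind, the levels persist as approximate eigenvalues to any prescribed order in $1/N$, also for negative scattering length.
\end{abstract}

\section{Introduction and main result}

Let $\Lambda=\bR^3/\bZ^3$, identified with the cube $[-1/2;1/2]^3$. A gas of $N$ bosons in the Gross-Pitaevskii regime is described by the Hamilton operator
\begin{equation}\label{eq:HN}
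H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}v(x_i-x_j),\qquad v(x)=\sum_{m\in\bZ^3}N^2V(N(x+m)),
\end{equation}
defined as a form sum on $L^2_s(\Lambda^N)$. We denote its eigenvalues by $E_{N,1}\le E_{N,2}\le\dots$, counted with multiplicity. The potential $V=V_+-V_-$ may change sign. We assume throughout that it is even and that
\begin{equation}\label{eq:V}
V\in L^1(\bR^3),\qquad V_-\in L^2(\bR^3),\qquad |V(x)|\le C|x|^{-9/2}\ \text{ for large }|x|.
\end{equation}
This allows van der Waals tails. If $-2\Delta+V$ has neither a bound state nor a zero-energy resonance, the scattering length $\fa$ is defined by
\begin{equation}\label{eq:scat}
(-2\Delta+V)f=0,\qquad f(x)\to1\ \text{ as }|x|\to\infty,\qquad 8\pi\fa=\int Vf .
\end{equation}

Let $\Lambda_+^*=2\pi\bZ^3\setminus\{0\}$ and, for $\fa>-\pi/4$, let $\eps_p=\sqrt{|p|^4+16\pi\fa p^2}$. Bogoliubov theory predicts the ground state energy
\begin{equation}\label{eq:EB}
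E_N^B=4\pi\fa(N-1)+e_\Lambda\fa^2+\frac12\sum_{p\in\Lambda^*_+}\Big[\eps_p-p^2-8\pi\fa+\frac{(8\pi\fa)^2}{2p^2}\Big]
\end{equation}
and the excitation energies $\sum_pn_p\eps_p$, with $n_p\in\{0,1,\dots\}$. We list the latter as $0=\nu_1<\nu_2\le\dots$, again with multiplicity. In \eqref{eq:EB}, $e_\Lambda=-16\pi^2G_0$, where
\[
G(x)=\sum_{p\in\Lambda_+^*}\frac{e^{ip\cdot x}}{p^2}=\frac1{4\pi|x|}+G_0+O(|x|^2).
\]
This is the constant of \cite[Lemma 5.4]{BBCS}.

Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} proved these predictions, with error $O((1+\nu_j^3)N^{-1/4})$, for $V\in L^3$ non-negative, radial and compactly supported. Shorter proofs are given in \cite{HST,Br}, and trapped gases are treated in \cite{BSS,NT}. Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} found the next term of the ground state energy, of order $(\log N)/N$. Reichmann and Triay \cite{RT} removed radial symmetry and compact support.

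All these works require $V\ge0$. The natural replacement for positivity is the absence of bound states of any number of particles; see \cite[Chapter 2]{LSSY}. Lee \cite{Lee} and Yin \cite{Yin} obtained the leading order of the energy for potentials with a repulsive core and a sufficiently weak attractive part. For a similar class, Jeblick and Pickl \cite{JP} derived the time-dependent Gross-Pitaevskii equation. The general sign-changing case is described as open in \cite{RT}.

To measure the distance from binding, let $\lambda_M\in[0;\infty]$ be the supremum of all $\lambda\ge0$ such that
\begin{equation}\label{eq:nb}
\sum_{j=1}^n-\Delta_{x_j}+\sum_{i<j\le n}(V_+-\lambda V_-)(x_i-x_j)\ge0\quad\text{on }L_s^2(\bR^{3n}),\text{ for all }n\le M,
\end{equation}
and let $\lambda_*=\inf_M\lambda_M$. For $V\ge0$ we have $\lambda_*=\infty$. We write $\cN_+$ for the number of particles with non-zero momentum.

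\begin{theorem}\label{thm:main}
Let $V$ be even and satisfy \eqref{eq:V}.
\begin{itemize}
\item[i)] If $\lambda_*>1$, then $\fa\ge0$ and there are $c,C>0$ such that, for $N$ large enough,
\begin{equation}\label{eq:main}
\big|E_{N,j}-E_N^B-\nu_j\big|\le C(1+\nu_j)^5N^{-1/2}\qquad\text{whenever }\nu_j\le N^{1/10}.
\end{equation}
Moreover, $H_N-E_{N,1}\ge c\,\cN_+-C$.
\item[ii)] If $\lambda_*<1$, then $E_{N,1}\le-cN^3$ for some $c>0$ and all large $N$.
\item[iii)] Let $\lambda_2>1$ and $\fa>-\pi/4$. Suppose that, for some $n$, the operator in \eqref{eq:nb} with $\lambda=1$ has the eigenvalue zero after removal of the center of mass. Then there is a $j$ for which $E_{N,j}-E_N^B$ does not converge to $\nu_j$.
\end{itemize}
\end{theorem}

{\it Remarks.}
\begin{itemize}
\item[1)] In the family $V_+-tV_-$, Bogoliubov's formulas hold for every $t<\lambda_*$ and fail for every $t>\lambda_*$. Appendix \ref{app:ex} shows that $\lambda_*>0$ if $V$ has a repulsive core and $V_-$ is bounded.
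\item[2)] Part iii) concerns the threshold itself. If $\lambda_n=1<\lambda_{n-1}$ for some $n\ge3$, the $n$-body system has a virtual level. For bounded $V$, such a level is an eigenvalue \cite{BBV}.
\item[3)] We do not decide whether \eqref{eq:main} holds when $\lambda_*=1$ but no finite cluster has a zero-energy bound state. Hard cores are not covered. For non-negative potentials, \cite{COSS} gives the ground state energy more precisely than \eqref{eq:main}.
\end{itemize}

Above the threshold, $E_N^B$ lies high in the spectrum of $H_N$. Our second theorem shows that the levels nevertheless remain very sharp if only large clusters bind. To state it we use the excitation map $U_N$, recalled in Section \ref{sec:fock}, and
\[
T=\exp\Big[\frac12\sum_{p\in\Lambda_+^*}\tau_p(a_p^*a_{-p}^*-a_pa_{-p})\Big],\qquad\tau_p=-\frac14\log\Big(1+\frac{16\pi\fa}{p^2}\Big).
\]
Let $\cE_\nu$ be the span of the vectors $T\prod_p(a_p^*)^{n_p}\Omega$ with $\sum_pn_p\eps_p=\nu$.

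\begin{theorem}\label{thm:meta}
There is an absolute constant $C_0\in\mathbb N$ with the following property. Let $k,n\ge1$ be integers and let $V$ be even and satisfy \eqref{eq:V}. Assume that $\lambda_M>1$ for $M=n+C_0k^2$ and that $\fa>-\pi/4$. Let $\nu$ be a level all of whose occupation numbers satisfy $\sum_pn_p\le n$. Then, for every large $N$, there are an orthonormal basis $(\xi_i)$ of $\cE_\nu$, real numbers $E_i=E_N^B+\nu+O(N^{-1/2})$ and vectors $\Psi_i\in L^2_s(\Lambda^N)$ such that
\[
\|U_N\Psi_i-\xi_i\|\le CN^{-1/2},\qquad\Psi_i=\one\big(|H_N-E_i|\le N^{-k}\big)\Psi_i .
\]
\end{theorem}

In particular, the states $U_N^*\xi_i$ are stationary up to errors $o(1)$ for all times $|t|\ll N^k$. By Sobolev's inequality, $\lambda_M>1$ if $\|V_-\|_{3/2}\le c/M$. The theorem therefore applies to weak, purely attractive potentials. It applies with every $k$ if $\lambda_M>1$ for all finite $M$. In the mean-field regime, Bogoliubov levels far above the ground state were studied by Nam and Seiringer \cite{NS}.

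We now describe the proof. In the works quoted above, positivity is used in Dyson's lemma and to drop the renormalized interaction among the excitations. We keep this interaction together with the kinetic energy, and we apply \eqref{eq:nb} to the quasi-particles of a Bogoliubov transformation. This costs a large multiple of the number of excitations. To absorb the cost, we replace all modes with $|p|\le K$ by a classical field, as in \cite{LSY,LS}. The remaining particles have kinetic energy at least $K^2$, while their coupling to a field of bounded energy is only of order $K$. This gives condensation at the optimal rate, together with a bound on the renormalized energy of low-lying states.

With this bound, the spectrum can be identified from explicit approximate eigenvectors, whose error needs to be small only in the dual of the energy norm. We use a completion of squares of the type introduced by Brooks \cite{Br}. The cubic correction is a variant of those in \cite{BBCS,COSS}, but it is not exponentiated. Theorem \ref{thm:meta} follows by iterating the construction, which involves only finitely many quasi-particles at each order.

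Section \ref{sec:fock} transfers \eqref{eq:nb} to quasi-particles on the torus. Section \ref{sec:ex} introduces the excitation Hamiltonian, and Section \ref{sec:apri} proves the a-priori bounds. Section \ref{sec:diag} states the properties of the approximate eigenvectors. The theorems are proved in Sections \ref{sec:proof} and \ref{sec:meta}. The construction of the approximate eigenvectors is deferred to Section \ref{sec:cubic}.

\section{Fock space}\label{sec:fock}

Let $\cF$ be the bosonic Fock space over $L^2(\Lambda)$, with vacuum $\Omega$ and annihilation operators $a_p$ and $a_x=\sum_pe^{ip\cdot x}a_p$. We set
\[
\cN=\sum_pa_p^*a_p,\qquad\cK=\sum_pp^2a_p^*a_p,\qquad\cV_w=\frac12\int w(x-y)a_x^*a_y^*a_xa_y\,dxdy .
\]
A superscript $\le n$ indicates the restriction $\cN\le n$. Let $\cF_+\subset\cF$ be the subspace without particles of momentum zero. When we work on $\cF_+$, the zero mode is omitted from $a_x^*$. The unitary map $U_N:L^2_s(\Lambda^N)\to\cF_+^{\le N}$ of \cite{LNSS} deletes the particles of momentum zero. It leaves $a_p$ unchanged for $p\ne0$ and turns $a_0$ into $\sqrt{N-\cN}$. We extend $U_N^*$ by zero to $\cF_+$.

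We will often use the standard bound
\begin{equation}\label{eq:cre}
\Big\|\int a^*_{x_1}\cdots a^*_{x_n}\Xi(x)\,dx\Big\|^2\le\int\|(\cN+n)^{n/2}\Xi(x)\|^2dx
\end{equation}
for vector valued functions $\Xi$, and its analogue in momentum space. Throughout, $N$ is large and constants do not depend on $N$. Note that $\|v\|_1\le C/N$.

For a pair $X=(X_x,X_{xy})$ of vector valued functions, put
\[
Q_w(X)=\int\|X_x\|^2dx+\frac12\int w(x-y)\|X_{xy}\|^2dxdy .
\]
If $Q_v(X)\ge\eps Q_{|v|}(X)-B$, then the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:pert}
Q_v(X+Y)\ge\frac\eps2Q_{|v|}(X+Y)-B-C_\eps Q_{|v|}(Y).
\end{equation}

\begin{lemma}\label{lm:coer}
If $\lambda_*>1$, there are $\eps,C>0$ such that, on $\cF$,
\[
\cK+\cV_v\ge\eps(\cK+\cV_{|v|})-C\cN-CN^{-5/2}\cN^2 .
\]
If only $\lambda_M>1$, the same holds on $\cF^{\le M}$.
\end{lemma}

\begin{proof}
By \eqref{eq:nb}, $\sum V_-\le\lambda^{-1}(\sum-\Delta+\sum V_+)$ for some $\lambda>1$. Hence there is $\eps>0$ with
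\[
\sum-\Delta+\sum V\ge3\eps\Big(\sum-\Delta+\sum|V|\Big).
\]
By scaling, the same holds for $N^2V(N\cdot)$.

We pass to the torus by sliding, as in \cite{CLY}. Let $0\le\chi\le1$ be smooth and supported in the open unit cube, and let $\chi_u=\chi(\cdot-u)$. The map $h\mapsto\chi_uh\oplus(1-\chi_u^2)^{1/2}h$ is an isometry from $L^2(\Lambda)$ into $L^2(\bR^3)\oplus L^2(\Lambda)$. We second quantize it and trace out the second factor. This turns a state on $\cF$ into a state over $\bR^3$ whose reduced densities are multiplied by $\chi_u$ in every variable, and it does not increase the number of particles; see \cite{Lew}. Applying the last inequality to this state and averaging over $u$, we find
\[
(1-3\eps)\big(\|\chi\|_2^2\,\cK+\|\nabla\chi\|_2^2\,\cN\big)+\cV_w\ge0 .
\]
Here $w$ is the periodization of $\varkappa(x)N^2(V-3\eps|V|)(Nx)$, with $\varkappa(x)=\int\chi(y)^2\chi(x+y)^2dy$.

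Choose $\chi$ so close to a characteristic function that $(1-3\eps)\|\chi\|_2^2\le(1-\eps)\varkappa(0)$. The function $\varkappa$ is continuous, and $N^2V(Nx)=O(N^{-5/2})$ outside any fixed neighborhood of the origin. Therefore $w\le\varkappa(0)(v-\eps|v|)+CN^{-5/2}$, and the claim follows.
\end{proof}

The next lemma shows that this inequality survives the introduction of pair correlations. We write $k_x=k(x,\cdot)$.

\begin{lemma}\label{lm:dress}
Let $\lambda_*>1$. Let $k\in H^1(\Lambda^2)$ be bounded and symmetric, with $\sup_x\|k_x\|_2+\|\nabla_xk\|_{\rm op}\le\kappa$. For $\Xi\in\cF^{\le N}$ in the form domain of $\cK+\cV_{|v|}$, set
\[
X=\Big(\nabla_x\big(a_x-a^*(k_x)\big)\Xi,\ \big(a_xa_y-k(x,y)\big)\Xi\Big).
\]
Then $Q_v(X)\ge\frac\eps2Q_{|v|}(X)-C_\kappa\langle\Xi,(\cN+1)\Xi\rangle$.
\end{lemma}

\begin{proof}
Let $\gamma=(1+kk^*)^{1/2}$. The operators $\beta_x=\int[\gamma(x,y)a_y-k(x,y)a_y^*]\,dy$ satisfy the canonical commutation relations. Since $k$ is Hilbert-Schmidt, they are unitarily equivalent to the $a_x$ \cite{Sh}. Lemma \ref{lm:coer}, applied to $X'=(\nabla\beta_x\Xi,\beta_x\beta_y\Xi)$, gives
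\[
Q_v(X')\ge\eps Q_{|v|}(X')-C_\kappa\langle\Xi,(\cN+1)\Xi\rangle,
\]
where we used $\cN\le N$ on $\Xi$.

We have $\gamma-1=km$ with $\|m\|_{\rm op}\le1$, so $\gamma-1$ obeys the same two bounds as $k$. The first component of $X-X'$ therefore contributes at most $C_\kappa\langle\Xi,\cN\Xi\rangle$ to $Q_{|v|}(X-X')$. After normal ordering, the second component has norm at most
\[
C_\kappa\big(\|(\cN+1)^{1/2}a_x\Xi\|+\|(\cN+1)^{1/2}a_y\Xi\|+\|(\cN+1)\Xi\|\big).
\]
It contributes at most $C_\kappa\|v\|_1\|(\cN+1)\Xi\|^2\le C_\kappa\langle\Xi,(\cN+1)\Xi\rangle$. We conclude with \eqref{eq:pert}.
\end{proof}

\section{Excitation Hamiltonians}\label{sec:ex}

In this section we only assume $\lambda_2>1$. With $f$ from \eqref{eq:scat}, we define on the cube
\[
F(x)=f(Nx),\qquad g=NvF,\qquad\eta=-\tfrac12G*g,\qquad r=N(F-1)-\eta .
\]
The Fourier coefficients of $\eta$ are $\eta_p=-g_p/(2p^2)$ for $p\ne0$, and $\eta_0=0$. The following lemma is proved in Appendix \ref{app:scat}.

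\begin{lemma}\label{lm:scat}
We have
\begin{gather*}
\|F\|_\infty+\|g\|_1+\|r\|_\infty+\|\eta\|_2+\||x|\nabla\eta\|_2\le C,\qquad\|\eta\|_\infty+\|\eta\|_4^4+\|\nabla\eta\|_2^2\le CN,\\
|g_p-8\pi\fa|\le C\min\big\{1,((1+|p|)/N)^{3/2}\big\}.
\end{gather*}
Moreover, with $e=N^{-1}\int g(1-r/N)$,
\[
E_N^0:=\frac e2N(N-1)=4\pi\fa(N-1)+e_\Lambda\fa^2+O(N^{-1/2}).
\]
\end{lemma}

Let $\hat c_p=a_p-N^{-1}\eta_pa_{-p}^*a_0^2$ and $\hat\psi_{xy}=a_xa_y-F(x-y)a_0^2$. Then
\begin{equation}\label{eq:square}
H_N=\frac e2a_0^{*2}a_0^2+\sum_{p\ne0}p^2\Big[\hat c_p^*\hat c_p-\frac{\eta_p^2}{N^2}a_0^{*2}a_0^2\,a_p^*a_p\Big]+\frac12\int v(x-y)\,\hat\psi_{xy}^*\hat\psi_{xy}\,dxdy .
\end{equation}
To check this, expand the two squares. The terms $a_p^*a_{-p}^*a_0^2$ cancel because $2p^2\eta_p=-g_p$. The terms $a_0^{*2}a_0^2$ cancel because
\[
\int vF-\frac12\int vF^2-N^{-2}\|\nabla\eta\|_2^2=\frac12\int vF\,(2-F+\eta/N)=\frac e2 .
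\]

We denote by $\fh$ the sesquilinear form of $U_N(H_N-E_N^0)U_N^*$ on $\cF_+^{\le N}$. On the excitation space,
\[
\hat c_p=a_p-\eta_pa_{-p}^*\,\omega_2,\qquad\hat\psi_{xy}=a_xa_y+\sqrt N(a_x+a_y)\,\omega_1-(\eta+r)(x-y)\,\omega_2,
\]
where $\omega_1=\sqrt{1-\cN/N}$ and $\omega_2=N^{-1}\sqrt{(N-\cN)(N-\cN-1)}$. We compare these operators with
\[
c_p=a_p-\eta_pa_{-p}^*,\qquad\psi_{xy}=a_xa_y-\eta(x-y)+\sqrt N(a_x+a_y),
\]
and we compare $\fh$ with the following form on $\cF_+$:
\begin{equation}\label{eq:g}
\fg=-g_0\,\cN+\sum_{p\ne0}p^2\big(c_p^*c_p-\eta_p^2a_p^*a_p\big)+\frac12\int v(x-y)\,\psi_{xy}^*\psi_{xy}\,dxdy .
\end{equation}
It is bounded, uniformly in $N$, with respect to the energy norm
\[
\|\Xi\|_1^2=\|(\cN+1)^{1/2}\Xi\|^2+\sum_{p\ne0}p^2\|c_p\Xi\|^2+\int|v(x-y)|\,\|(a_xa_y-\eta(x-y))\Xi\|^2dxdy .
\]

We have $|\omega_j-1|\le C(\cN+1)/N$ and $\sum_pp^2\eta_p^2\,a_{-p}a_{-p}^*\le C(N+\cN)$. For $\Xi\in\cF_+^{\le N}$ and $m\in\{0,-1/2\}$, it follows that
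\begin{equation}\label{eq:diff}
\sum_pp^2\|(\cN+1)^m(\hat c_p-c_p)\Xi\|^2+\int|v|\,\|(\cN+1)^m(\hat\psi_{xy}-\psi_{xy})\Xi\|^2\le\frac CN\|(\cN+1)^{m+1}\Xi\|^2 .
\end{equation}
The terms of $\fh$ and $\fg$ outside the two squares differ by $O((\cN+1)^2/N)$. From \eqref{eq:diff} and the definitions of $\hat c_p$ and $\hat\psi_{xy}$, we also obtain
\begin{equation}\label{eq:crude}
\|U_N\Psi\|_1^2\le C\langle\Psi,(\cK+\cV_{|v|}+N)\Psi\rangle\le C'\big(\|U_N\Psi\|_1^2+N\|\Psi\|^2\big).
\end{equation}

In position space we write $c_x=\sum_{p\ne0}e^{ip\cdot x}c_p$ and $d_x=\int\eta(x-y)a_y^*dy$. Then $a_x=c_x+d_x$, $[c_x,c_y]=0$ and $[c_x,a_y^*]=\delta(x-y)-1$. In particular,
\begin{equation}\label{eq:order}
a_xa_y-\eta(x-y)=c_xc_y+d_xc_y+d_yc_x+d_xd_y .
\end{equation}

\section{Bounds on excitation vectors}\label{sec:apri}

For non-negative potentials, the lower bound in the next proposition is due to \cite{BBCS2}. That the absence of bound states forces $\fa\ge0$ was shown by Seiringer \cite{Sei}; we include a proof under our assumptions.

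\begin{prop}\label{prop:bec}
If $\lambda_*>1$, then $\fa\ge0$ and $H_N\ge4\pi\fa N+c\,\cN_+-C$ for some $c,C>0$.
\end{prop}

\begin{proof}
Let $\ph$ be a trigonometric polynomial and $\phi=\sqrt N\ph$. For normalized $\Xi\in\cF$ we write $\langle\cdot\rangle=\langle\Xi,\cdot\,\Xi\rangle$ and
\[
I(\phi,\Xi)=\|\nabla\phi\|_2^2+\langle\cK\rangle+\frac12\int v(x-y)\|(\phi(x)+a_x)(\phi(y)+a_y)\Xi\|^2dxdy .
\]
In both applications below, $a(\Delta\phi)\Xi=0$. Then $I$ is the expectation of $\cK+\cV_v$ in the Weyl translate of $\Xi$ by $\phi$.

\medskip
{\it Step 1: Completing the square.} For a cutoff $K'$, let $\eta^>$ be the part of $\eta$ with momenta $|p|>K'$, and let $g^<$ be the part of $g$ with $|p|\le K'$. In this proof, $C_*$ and $O_*(1)$ may depend on $K'$, on the degree of $\ph$ and on a bound for $\|\ph\|_2$.

Let $X$ be as in Lemma \ref{lm:dress}, with $k(x,y)=\eta^>(x-y)\ph(x)\ph(y)$, and let
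\[
Y=\big(0,\ (\phi(x)a_y+\phi(y)a_x+b(x,y))\Xi\big),\qquad b=k-(F-1)\,\phi\otimes\phi .
\]
Here $F$, like $g$ and $\eta$ below, is evaluated at $x-y$. By Lemma \ref{lm:scat}, $|b|\le C_*$. The second component of $X+Y$ is $[(\phi(x)+a_x)(\phi(y)+a_y)-F\phi(x)\phi(y)]\Xi$. Expanding $Q_v(X+Y)$, we obtain
\begin{equation}\label{eq:I}
\begin{split}
I(\phi,\Xi)=\;&\|\nabla\phi\|_2^2+I_0+Q_v(X+Y)+2\sqrt N\re\langle a(h)\rangle\\
&+\re\int\overline{\rho(x,y)}\langle a_xa_y\rangle\,dxdy-\int\|a(\nabla_xk_x)\Xi\|^2dx,
\end{split}
\end{equation}
where $h=(g*|\ph|^2)\ph$, $I_0=\int vF(1-F/2)|\phi\otimes\phi|^2-\|\nabla_xk\|_2^2$, and
\begin{align*}
\rho&=(-\Delta_x-\Delta_y)k+g\,\ph\otimes\ph\\
&=g^<\,\ph\otimes\ph-2\nabla\eta^>\cdot(\nabla\ph\otimes\ph-\ph\otimes\nabla\ph)-\eta^>(\Delta\ph\otimes\ph+\ph\otimes\Delta\ph).
\end{align*}
The factor multiplying $\nabla\eta^>$ vanishes on the diagonal, so Lemma \ref{lm:scat} gives $\|\rho\|_2\le C_*$. Using $2\|\nabla_xk\|_2^2=\langle k,\rho-g\,\ph\otimes\ph\rangle$ and $\eta^>=N(F-1)+O_*(1)$, we find
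\begin{equation}\label{eq:I0}
I_0=\frac N2\int g(x-y)|\ph(x)|^2|\ph(y)|^2dxdy+O_*(1)=4\pi\fa N\|\ph\|_4^4+O_*(1).
\end{equation}

\medskip
{\it Step 2: Sign of $\fa$.} Let $\ph$ be a constant $t>0$, and let $\Xi$ be the vacuum of the operators $\beta_x$ in the proof of Lemma \ref{lm:dress}. Then $\langle\cN^2\rangle\le C_*$ and $\langle a(h)\rangle=0$. Since $X'=0$, that proof also gives $Q_{|v|}(X)\le C_*$. Thus $I=4\pi\fa Nt^4+O_*(1)$. On the other hand, $I\ge-CNt^2-C_*$ by Lemma \ref{lm:coer}. Letting $N\to\infty$ and then $t\to\infty$ shows that $\fa\ge0$.

\medskip
{\it Step 3: Lower bound for a fixed field.} Now let $\ph$ contain only momenta $|p|\le K$, and let $\Xi\in\cF^{\le N}$ contain only momenta $|p|>K$. We claim that, if $K$ is a sufficiently large constant,
\begin{equation}\label{eq:claim}
\begin{split}
I(\phi,\Xi)\ge\;&8\pi\fa\big(\|\phi\|_2^2+\langle\cN\rangle\big)-4\pi\fa N+c\big(\|\nabla\phi\|_2^2+\langle\cN\rangle\big)\\
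&-C-CN^{-1}\big(\|\phi\|_2^2-N\big)_+^2 .
\end{split}
\end{equation}
Lemma \ref{lm:coer} gives $I\ge\eps\|\nabla\phi\|_2^2-C(\|\phi\|_2^2+N)^2/N$. This implies \eqref{eq:claim} if $\|\ph\|_2^2\ge2$ or if $\|\nabla\ph\|_2^2\ge L$, where $L$ is a large constant independent of $K$.

In the remaining case, the Cauchy-Schwarz inequality in momentum space gives
\[
\|\ph\|_\infty^2\le CK\|\ph\|_{H^1}^2\le CK .
\]
For the rest of this step, $c$ and $C$ do not depend on $K$ or $K'$. Given $K$, we choose $K'$ so large that Lemma \ref{lm:dress} applies with $\kappa=1/4$ and that $\|\rho\|_{\rm op}\le CK$. This is possible because $\|\eta^>\|_2$ and $\sup_{|p|>K'}|p\eta_p|$ tend to zero as $K'\to\infty$, uniformly in $N$, while $|g_p|\le C$. Since
\[
\Big|\int\overline\rho\,\langle a_xa_y\rangle\Big|\le\langle\cN\rangle^{1/2}\big(\|\rho\|_{\rm op}^2\langle\cN\rangle+\|\rho\|_2^2\big)^{1/2},
\]
the second line of \eqref{eq:I} is at least $-CK\langle\cN\rangle-C_*$.

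Next, $Q_{|v|}(Y)\le CK\langle\cN\rangle+C_*$. Keeping only the momenta $|p|>K$ in $X_x$ and using $\|k\|_2\le1/4$, we have $\int\|X_x\|^2dx\ge K^2\langle\cN\rangle/4-C_*$. Lemma \ref{lm:dress} and \eqref{eq:pert} therefore give
\[
Q_v(X+Y)\ge(2cK^2-CK)\langle\cN\rangle-C_* .
\]

Finally, only the momenta $|p|>K$ of $h$ contribute to $\langle a(h)\rangle$. This part of $h$ has norm at most $K^{-1}\|\nabla h\|_2\le CK^{-1}\|\ph\|_\infty^2\|\nabla\ph\|_2\le C\|\nabla\ph\|_2$. Hence
\[
2\sqrt N|\langle a(h)\rangle|\le cK^2\langle\cN\rangle+CK^{-2}\|\nabla\phi\|_2^2 .
\]
Since $\fa\ge0$ and $\|\ph\|_4^4\ge2\|\ph\|_2^2-1$, these bounds and \eqref{eq:I0} prove \eqref{eq:claim} for large $K$.

\medskip
{\it Step 4: Coherent states.} Let $\Psi\in L^2_s(\Lambda^N)$ be normalized and in the form domain. Let $d$ be the number of modes with $|p|\le K$. For $z\in\mathbb C^d$, let $|z\rangle$ be the coherent state of these modes with field $\phi=\sum_{|p|\le K}z_pe^{ip\cdot x}$. Let $\Xi_z$ be the normalized partial inner product $\langle z|\Psi\rangle$, and let $d\mu=\|\langle z|\Psi\rangle\|^2\pi^{-d}dz$. This is a probability measure.

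Normal and anti-normal ordering of the $d$ modes in $\cK+\cV_v$ differ by contractions bounded by $C_K[1+\|v\|_1(\|\phi\|_2^2+\cN)]$; compare \cite{LSY}. Therefore
\[
\langle\Psi,H_N\Psi\rangle\ge\int I(\phi,\Xi_z)\,d\mu-C_K .
\]
In the same way,
\[
\int\big(\|\phi\|_2^2+\langle\cN\rangle\big)d\mu=N+d,\qquad\int\big(\|\nabla\phi\|_2^2+\langle\cN\rangle\big)d\mu\ge\langle\Psi,\cN_+\Psi\rangle .
\]
Under $\mu$, the law of $\|\phi\|_2^2$ is a mixture of Gamma distributions with mean and variance $n+d$, where $n\le N$. Thus $\int(\|\phi\|_2^2-N)_+^2d\mu\le C_KN$. Integrating \eqref{eq:claim} completes the proof.
\end{proof}

\begin{cor}\label{cor:apri}
If $\lambda_*>1$, then $\|U_N\Psi\|_1^2\le C\langle\Psi,(H_N-E_N^0+C)\Psi\rangle$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lm:dress} to $\Xi=U_N\Psi$, with $k(x,y)=\eta(x-y)$. The term $\sqrt N(a_x+a_y)$ and the differences in \eqref{eq:diff} are perturbations of size $C\langle\Xi,(\cN+1)\Xi\rangle$ in the sense of \eqref{eq:pert}. By \eqref{eq:square},
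\[
\fh(\Xi,\Xi)\ge c\|\Xi\|_1^2-C\langle\Xi,(\cN+1)\Xi\rangle .
\]
Proposition \ref{prop:bec} controls the last term.
\end{proof}

\section{Diagonalization of the quadratic Hamiltonian}\label{sec:diag}

In this section we assume $\lambda_2>1$ and $\fa>-\pi/4$. On $\cF_+$ we consider
\begin{align*}
\bH_N&=\sum_{p\ne0}\big[p^2c_p^*c_p+(g_p-p^2\eta_p^2)a_p^*a_p\big]\\
&=\sum_{p\ne0}\Big[(p^2+g_p)a_p^*a_p+\frac{g_p}2(a_p^*a_{-p}^*+a_pa_{-p})+\frac{g_p^2}{4p^2}\Big].
\end{align*}
The first line shows that $\langle\Xi,\bH_N\Xi\rangle\le C\|\Xi\|_1^2$. By Lemma \ref{lm:scat}, $p^2+2g_p\ge cp^2$. Let $T_N$ be defined like $T$, with $8\pi\fa$ replaced by $g_p$, and let $\beta_p=T_Na_pT_N^*$. Then
\[
\bH_N=\frac12\sum_{p\ne0}\Big[\sqrt{|p|^4+2g_pp^2}-p^2-g_p+\frac{g_p^2}{2p^2}\Big]+\sum_{p\ne0}\sqrt{|p|^4+2g_pp^2}\;\beta_p^*\beta_p .
\]
Lemma \ref{lm:scat} gives $|g_p-8\pi\fa|\le Cp^2/N$ and $\sum_p|g_p-8\pi\fa|\,|p|^{-4}\le C/N$. The eigenvalues $\mu_j$ of $\bH_N$ therefore satisfy
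\begin{equation}\label{eq:mu}
E_N^0+\mu_j=E_N^B+\nu_j+O\big(N^{-1/2}+\nu_j/N\big).
\end{equation}
Similarly, $\|(T_N-T)\xi\|\le CN^{-1/2}\|(\cN+1)\xi\|$.

The coefficients defining $T_N$ equal $\eta_p+O(|p|^{-4})$, so that
\begin{equation}\label{eq:cbeta}
c_p=\big(1+O(|p|^{-4})\big)\beta_p+O(|p|^{-4})\,\beta_{-p}^* .
\end{equation}
We set $\cN_\beta=\sum_p\beta_p^*\beta_p$ and $\bD=\sum_pp^2\beta_p^*\beta_p$. Let $\cX_n$ be the Hilbert space of all $\Xi=\one(\cN_\beta\le n)\Xi$ with $\|\Xi\|_1<\infty$. Expressing $\cN$ through $\beta_p$ and $\beta_p^*$, we see that, for $n\ge1$,
\begin{equation}\label{eq:mom}
\|(\cN+1)^m\one(\cN_\beta\le n)\|\le C_mn^m .
\end{equation}

\begin{lemma}\label{lm:hg}
Let $1\le n\le N^{1/2}$ and $\Xi\in\cX_n$. Then $\|\one(\cN>N)\Xi\|_1\le C_mN^{-m}\|\Xi\|_1$ for every $m$. Moreover, for $\Xi'\in\cF_+^{\le N}$,
\[
\big|\fh(\Xi',\one(\cN\le N)\Xi)-\fg(\Xi',\Xi)\big|\le C(n/N)^{1/2}\|\Xi'\|_1\|\Xi\|_1 .
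\]
\end{lemma}

\begin{proof}
All vectors appearing in the definition of $\|\Xi\|_1$ have $\cN_\beta\le n+2$. By \eqref{eq:mom}, inserting a weight $(\cN+1)^m$ in front of them costs a factor $C_mn^m$. Up to factors $CN^{1/2}$, the energy norm and its weighted versions are equivalent to the corresponding norms for $\cK+\cV_{|v|}+1$. This operator commutes with $\cN$, and the first claim follows.

For the second claim we use \eqref{eq:diff}. If a difference acts on $\Xi$, we take $m=0$. If it acts on $\Xi'$, we take $m=-1/2$ and move the weight $(\cN+1)^{1/2}$ to the side of $\Xi$.
\end{proof}

The following proposition provides the approximate eigenvectors. It is proved in Section \ref{sec:cubic}.

\begin{prop}\label{prop:test}
There is an operator $A$, cubic in creation and annihilation operators, with the following properties. Set $\Theta=1+N^{-1/2}A$. For $\zeta\ge1$ and normalized $\xi=\one(\bD\le\zeta)\xi$, we have $\|A\xi\|\le C\zeta^2$ and
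\begin{equation}\label{eq:norms}
\begin{split}
\|\xi\|_1&\le C\|(\bD+1)^{1/2}\xi\|+C\zeta^2N^{-1/2},\\
N^{-1/2}\|A\xi\|_1&\le C\|(\cN+1)\xi\|+C\zeta^4N^{-1/2}.
\end{split}
\end{equation}
Moreover, for all $\Xi\in\cF_+$ of finite energy norm,
\begin{equation}\label{eq:test}
\big|\fg(\Xi,\Theta\xi)-\langle\Xi,\bH_N\xi\rangle\big|\le C\zeta^4N^{-1/2}\|\Xi\|_1 .
\end{equation}
\end{prop}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

{\it Part i).} Let $h=H_N-E_N^0$ and $\zeta=1+\nu_j\le2N^{1/10}$. Let $P=\one(\bH_N\le L\zeta)$, where $L$ is a large constant. On the range of $P$ we have $\bD\le C\zeta$. For normalized $\xi=P\xi$, Lemma \ref{lm:hg} and Proposition \ref{prop:test} give
\begin{equation}\label{eq:inter}
\begin{gathered}
\|\Theta\xi-\xi\|\le C\zeta^2N^{-1/2},\qquad\|\Theta\xi\|_1\le C\zeta,\\
\big|\langle\Psi,hU_N^*\Theta\xi\rangle-\langle U_N\Psi,\bH_N\xi\rangle\big|\le C\zeta^4N^{-1/2}\|U_N\Psi\|_1
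\end{gathered}
\end{equation}
for every $\Psi$ in the form domain. We take $\Psi=U_N^*\Theta\xi$, with $\xi$ in the span of the first $j$ eigenvectors of $\bH_N$. The min-max principle yields
\[
E_{N,j}-E_N^0\le\mu_j+C\delta,\qquad\delta=\zeta^5N^{-1/2}.
\]

For the lower bound, let $\mathcal Y$ be the span of the first $j$ eigenvectors of $H_N$. By the upper bound and Corollary \ref{cor:apri}, a normalized $\Psi\in\mathcal Y$ satisfies $\|h\Psi\|\le C\zeta$ and $\|U_N\Psi\|_1^2\le C\zeta$, with $C$ independent of $L$. Hence $\langle U_N\Psi,\bH_NU_N\Psi\rangle\le C\zeta$. If $L$ is large, the map $B=PU_N|_{\mathcal Y}$ therefore satisfies $1/2\le B^*B\le1$.

By \eqref{eq:inter}, $\|Bh-\bH_NB\|\le C\delta$, and so $\|[B^*B,h]\|\le C\delta$ on $\mathcal Y$. The formula $x^{-1/2}=\pi^{-1}\int_0^\infty t^{-1/2}(t+x)^{-1}dt$ gives the same bound for $[(B^*B)^{-1/2},h]$. The isometry $W=B(B^*B)^{-1/2}$ thus satisfies $\|W^*\bH_NW-h\|\le C\delta$ on $\mathcal Y$. By the min-max principle,
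\[
\mu_j\le E_{N,j}-E_N^0+C\delta .
\]
With \eqref{eq:mu}, this proves \eqref{eq:main}. The other claims of part i) now follow from Proposition \ref{prop:bec}.

\medskip
{\it Part ii).} Rescale so that the torus has side $N$. For some $n$ there is a compactly supported $n$-particle state of energy $-e_n<0$. Place $\lfloor N/n\rfloor$ copies of it on a lattice of large fixed spacing $D$, put the remaining particles at further lattice sites, and symmetrize. The supports are disjoint, so symmetrization does not change the energy. By \eqref{eq:V}, the interaction between different sites is at most $CnND^{-9/2}$. For large $D$ the total energy is below $-cN$. Undoing the scaling multiplies it by $N^2$.

\medskip
{\it Part iii).} Suppose that $E_{N,j}-E_N^B\to\nu_j$ for all $j$. The bounds \eqref{eq:inter} only require $\lambda_2>1$ and $\fa>-\pi/4$. They provide vectors $\Psi_{N,j}$ whose energies are $E_N^B+\nu_j+o(1)$ and for which the $U_N\Psi_{N,j}$ converge to an orthonormal family.

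Fix $J$ with $\nu_J<\nu_{J+1}$. Let $\Pi$ project onto the span of $\Psi_{N,1},\dots,\Psi_{N,J}$, and let $\Pi'$ project onto the first $J$ eigenvectors of $H_N$. The inequality
\[
\operatorname{tr}\Pi H_N\ge\sum_{j\le J}E_{N,j}+(E_{N,J+1}-E_{N,J})\operatorname{tr}\Pi(1-\Pi')
\]
shows that $\|\Pi-\Pi'\|\to0$. Since $J$ can be arbitrarily large, every normalized sequence $\Psi_N$ with $U_N\Psi_N\rightharpoonup0$ must satisfy $\langle\Psi_N,H_N\Psi_N\rangle-E_N^B\to\infty$. We construct a sequence that violates this.

Cut off the zero-energy eigenfunction smoothly at interparticle distances of order $N$, but below $N/4$. After rescaling, we obtain a translation invariant probability density $\sigma$ on $\Lambda^n$. By the IMS formula, $\sqrt\sigma$ has energy at most $C$. Let $\sigma'$ be the $(N-n)$-particle marginal of $|\Psi_{N,1}|^2$, with $\Psi_{N,1}$ normalized. Let $\Psi_N$ be the square root of the symmetrization of $\sigma\otimes\sigma'$.

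By \eqref{eq:crude}, the kinetic and the potential energy of $\Psi_{N,1}$ are both $O(N)$. The interaction between the two groups of particles is $n(N-n)\int v=O(1)$. Convexity of $\sigma\mapsto\int|\nabla\sqrt\sigma|^2$ therefore gives $\langle\Psi_N,H_N\Psi_N\rangle\le E_N^B+C$.

In the state $\Psi_N$, some pair has distance less than $N^{-3/4}$ with probability tending to one. If $\xi$ has finitely many particles and modes, then $\|a_xa_yU_N^*\xi\|\le CN$, so this event has probability $O(N^{-1/4})$ in the state $U_N^*\xi$. Hence $U_N\Psi_N\rightharpoonup0$, a contradiction. \qed

\section{Proof of Theorem \ref{thm:meta}}\label{sec:meta}

In this section all quasi-particle numbers are bounded, and constants may depend on them and on $\nu$. By \eqref{eq:order} and \eqref{eq:cbeta}, for $\Xi\in\cX_m$,
\begin{equation}\label{eq:beta}
\sum_pp^2\|(c_p-\beta_p)\Xi\|^2+\int|v|\,\|(\psi_{xy}-\beta_x\beta_y)\Xi\|^2\le C\|\Xi\|^2 .
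\end{equation}
Thus $\|\Xi\|_1^2$ is equivalent on $\cX_m$ to the form of $T_N(\cK+\cV_{|v|}+1)T_N^*$. Since $\beta_p\one(\cN_\beta\le m)=\one(\cN_\beta\le m-1)\beta_p$, it also follows that $\one(\cN_\beta\le m)$ is bounded in the energy norm. We use this projection to extend elements of the antidual $\cX_m^*$ to all vectors of finite energy norm. We write $\|\cdot\|_{-1}$ for the dual norm, and we regard forms as maps into the dual space.

Let $\fk=T_N(\cK+\cV_v)T_N^*$, which commutes with $\cN_\beta$. Expanding the squares in \eqref{eq:g} and using \eqref{eq:beta}, we can write
\begin{equation}\label{eq:split}
\fg=\fk+\fb+\fb^*,\qquad\|\fb\,\Xi\|_{-1}\le C\|\Xi\|,\qquad\|\fb^*\Xi\|\le C\|\Xi\|_1\qquad(\Xi\in\cX_m),
\end{equation}
where $\fb$ changes $\cN_\beta$ by at most four.

Let $\cE=T_NT^*\cE_\nu$, with orthogonal projection $P_\cE$. This is a spectral subspace of $\bH_N$. Its eigenvalues are within $C/N$ of a number $\mu$ independent of $N$. The rest of the spectrum stays at a positive distance from $\mu$.

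\begin{lemma}\label{lm:inv}
Let $n\le m\le M$. For every $R\in\cX_m^*$ there are $X\in\cX_{m+7}$ and $y\in\cE$, depending linearly on $R$, such that
\[
\|X\|_1+\|y\|\le C\|R\|_{-1},\qquad\|(\fg-\mu)X-R+y\|_{-1}\le CN^{-1/18}\|R\|_{-1}.
\]
\end{lemma}

\begin{proof}
Let $\|R\|_{-1}=1$, $\zeta=N^{1/9}$ and $P=\one(\bD\le\zeta)$. We write $\simeq$ for equality up to $O(N^{-1/18})$ in the dual norm. Note that $\zeta^{-1/2}=\zeta^4N^{-1/2}=N^{-1/18}$.

By Lemma \ref{lm:coer}, $\fk+L$ is coercive on $\cX_m$ for a large constant $L$. Set $X_1=(\fk+L)^{-1}R$ and $Y=PX_1$. Then $\|X_1\|_1\le C$ and $\|X_1-Y\|\le C\zeta^{-1/2}$. By \eqref{eq:norms}, $\|Y\|_1+N^{-1/2}\|AY\|_1\le C$. From \eqref{eq:split},
\[
(\fg-\mu)X_1\simeq R+\fb Y+\fb^*X_1-(L+\mu)X_1 .
\]
Since $\|\beta_x\beta_yY\|\le C\zeta^2$, we have $\fk Y\simeq\bD Y$. Comparing \eqref{eq:test} with \eqref{eq:split}, we obtain
\[
N^{-1/2}\fg AY+\fb Y\simeq(\bH_N-\bD)Y-\fb^*Y .
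\]
The operator $\bH_N-\bD$ is bounded by $C(\cN_\beta+1)$. Adding the two relations, we conclude that
\[
(\fg-\mu)(X_1+N^{-1/2}AY)\simeq R+Z,\qquad\|Z\|\le C,
\]
for a vector $Z$ with $\cN_\beta\le m+4$. Moreover, $Z\simeq PZ$.

Let $y=-P_\cE Z$ and $Y'=-(\bH_N-\mu)^{-1}(P-P_\cE)Z$. Then $\|(\bD+1)Y'\|\le C$. By Proposition \ref{prop:test}, the vector $X=X_1+N^{-1/2}AY+\Theta Y'$ has the required properties.
\end{proof}

Let $\ell=2k+8$. In the form $\fh$, we replace $\omega_1$ and $\omega_2$ by their Taylor polynomials of degree $\ell$ in $1/N$. This defines a symmetric form $\fh_\ell$ on $\cF_+$, which changes $\cN_\beta$ by at most $C_1\ell$, with $C_1$ absolute. The Taylor remainders are bounded by $C((\cN+1)/N)^{\ell+1}$. As in the proof of Lemma \ref{lm:hg}, we move all weights to the side of $\Xi\in\cX_m$. For $\Xi'\in\cF_+^{\le N}$, this gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
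\|(\fh_\ell-\fg)\Xi\|_{-1}\le CN^{-1/2}\|\Xi\|_1,\\
\big|\fh(\Xi',\one(\cN\le N)\Xi)-\fh_\ell(\Xi',\Xi)\big|\le CN^{-\ell}\|\Xi'\|_1\|\Xi\|_1 .
\end{gathered}
\end{equation}

We now construct linear maps $\Theta_j$ on $\cE$ and matrices $S_j:\cE\to\cE$, with residuals $R_j=\fh_\ell\Theta_j-\Theta_jS_j$. We start with $\Theta_0=\Theta|_\cE$ and $S_0=\mu$, so that $\|R_0\|_{-1}\le CN^{-1/2}$. Given $R_j$, take $X$ and $y$ from Lemma \ref{lm:inv} and put $\Theta_{j+1}=\Theta_j-X$ and $S_{j+1}=S_j+y$. Then
\[
R_{j+1}=\big[R_j-y-(\fh_\ell-\mu)X\big]+(1-\Theta_j)y+X(S_{j+1}-\mu).
\]
By induction,
\[
\|\Theta_j\|_1\le C,\qquad\|\Theta_j-1\|+\|S_j-\mu\|\le CN^{-1/2},\qquad\|R_j\|_{-1}\le CN^{-1/2-j/18}.
\]
We stop at $j=18\ell$. Each step adds at most $C_1\ell+7$ quasi-particles, so Lemma \ref{lm:inv} applies throughout if $C_0$ is large enough.

For this $j$, let $\Gamma=\Theta_j^*\Theta_j=1+O(N^{-1/2})$. Since $\fh_\ell$ is symmetric, $\Gamma^{1/2}S_j\Gamma^{-1/2}$ is within $O(N^{-\ell})$ of a Hermitian matrix. Let $\xi_i'$ be an orthonormal basis of its eigenvectors, with eigenvalues $s_i=\mu+O(N^{-1/2})$. Put
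\[
\xi_i=TT_N^*\xi_i',\qquad E_i=E_N^0+s_i,\qquad\Phi_i=U_N^*\Theta_j\Gamma^{-1/2}\xi_i' .
\]
Then $\|U_N\Phi_i-\xi_i\|\le CN^{-1/2}$. By \eqref{eq:taylor},
\[
|\langle\Psi,(H_N-E_i)\Phi_i\rangle|\le CN^{-\ell}\|U_N\Psi\|_1 .
\]

It remains to convert this into spectral localization. Since $\|v_-\|_2\le CN^{1/2}$, the Gagliardo-Nirenberg inequality gives $v_-\le(4N)^{-1}(-\Delta)+CN^5$. With \eqref{eq:crude}, we obtain $\|U_N\Psi\|_1^2\le C\langle\Psi,(H_N+CN^7)\Psi\rangle$. Hence
\[
\|(H_N+CN^7)^{-1/2}(H_N-E_i)\Phi_i\|\le CN^{-\ell}.
\]
By the spectral theorem, $\Psi_i=\one(|H_N-E_i|\le N^{-k})\Phi_i$ differs from $\Phi_i$ by at most $CN^{k+7/2-\ell}\le CN^{-1/2}$. \qed

\section{Analysis of the cubic correction}\label{sec:cubic}

In this section we prove Proposition \ref{prop:test}. All creation and annihilation operators carry non-zero momenta. We define $A=A_1+A_2+A_3$ by
\begin{align*}
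A_1&=\sum_{p,q}\eta_p\,a_p^*a_{q-p}^*c_q=\int a_x^*d_xc_x\,dx,\\
A_2&=\frac12\sum_{p,q}\eta_p\eta_q\,a_p^*a_q^*a_{-p-q}^*=\frac12\int a_x^*d_x^2\,dx,\\
A_3&=\sum_{|p|,|q|\le N}\chi_{p,q}\,a_p^*a_q^*a_{-p-q}^*,\qquad\chi_{p,q}=-\frac{p\cdot q\;\eta_p\eta_q}{p^2+q^2+(p+q)^2}.
\end{align*}

Let $\xi=\one(\bD\le\zeta)\xi$ be normalized. By Cauchy-Schwarz, $\|\beta_x\xi\|\le C\zeta^{1/4}\|\bD^{1/2}\xi\|$. With \eqref{eq:cbeta} and normal ordering we obtain, for $j\le3$ and uniformly in the positions,
\begin{equation}\label{eq:cb}
\begin{gathered}
\|c_{x_1}\cdots c_{x_j}\xi\|\le C\zeta^j,\qquad\sum_pp^2\|c_p\xi\|^2\le C\langle\xi,(\bD+1)\xi\rangle,\\
\sum_p|p|^4\|c_p\xi\|^2\le C\zeta^2,\qquad\sum_pp^2\|c_xc_p\xi\|^2\le C\zeta^3 .
\end{gathered}
\end{equation}
All vectors derived from $\xi$ below have $\cN_\beta\le\zeta+5$. By \eqref{eq:cre} and \eqref{eq:mom}, a product of creation operators with a square integrable kernel costs the norm of the kernel times $C\zeta^{1/2}$ for each factor. Since $|\chi_{p,q}|\le|\eta_p\eta_q|$, this gives $\|A\xi\|\le C\zeta^2$. With \eqref{eq:order}, it also gives the first bound in \eqref{eq:norms}.

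\subsection{Commutators with $A$}

Up to subtraction of the average over $x$, we have
\[
[c_x,A_1+A_2]=d_xc_x+\frac12d_x^2+\int\eta(x-y)\,a_y^*(c_y+d_y)\,dy .
\]
Up to subtraction of the averages over $x$ and $y$,
\[
[c_y,[c_x,A_1+A_2]]=\eta(x-y)(a_x+a_y)+\int\eta(x-z)\eta(y-z)\,a_z^*\,dz .
\]
The last kernel has $L^2$ norm at most $\|\eta\|_4^2\le CN^{1/2}$. The averages omitted in the second formula involve only $\|\eta\|_2$, and they are $O(\zeta)$ on $\xi$.

The kernel of $[c_x,A_3]$ has norm at most $C\|\eta\|_2^2$. The operator $[c_y,[c_x,A_3]]$ creates a single particle. Using $|\chi_{p,q}|\le C|p|^{-1}|q|^{-1}(p^2+q^2)^{-1}$, we bound its coefficient at momentum $q$, with $|q|\le2N$, by
\[
C\sum_{|p|\le N}\big(|\chi_{p,q}|+|\chi_{p,-p-q}|\big)\le\frac C{|q|}\log\frac{4N}{|q|}.
\]
The $\ell^2$ norm of this sequence is again $O(N^{1/2})$. With \eqref{eq:cb}, we conclude that
\begin{equation}\label{eq:comm}
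\begin{gathered}
\|c_xA\xi\|+\|[c_x,A]\xi\|+\|[c_x,A]c_y\xi\|+\Big(\sum_pp^2\|Ac_p\xi\|^2\Big)^{1/2}\le C\zeta^3,\\
c_xc_yA\xi=\eta(x-y)(a_x+a_y)\xi+O(\zeta^4N^{1/2}).
\end{gathered}
\end{equation}

\subsection{The potential energy}

We insert \eqref{eq:order} into the definition of $\psi_{xy}$ and use \eqref{eq:cb} and \eqref{eq:comm}. Since $1+\eta/N=F+O(1/N)$, we find, uniformly in $x$ and $y$,
\begin{equation}\label{eq:psi}
\psi_{xy}\Theta\xi=\sqrt N\,F(x-y)(a_x+a_y)\xi+O(\zeta^4).
\end{equation}
From now on, $\simeq$ denotes equality up to $O(\zeta^4N^{-1/2}\|\Xi\|_1)$. Since $\|v\|_1\le C/N$ and $\int a_x\,dx=0$,
\begin{equation}\label{eq:pot}
\begin{split}
\frac12\int v\,\langle\psi_{xy}\Xi,\psi_{xy}\Theta\xi\rangle&\simeq N^{-1/2}\int g(x-y)\langle\psi_{xy}\Xi,a_x\xi\rangle\\
&=\sum_p(g_0+g_p)\langle a_p\Xi,a_p\xi\rangle+N^{-1/2}\int g(x-y)\langle a_xa_y\Xi,a_x\xi\rangle .
\end{split}
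\end{equation}

\subsection{The kinetic energy}

By \eqref{eq:comm} and $c_p^*=a_p^*-\eta_pa_{-p}$,
\begin{equation}\label{eq:kin}
\begin{split}
\sum_pp^2\langle c_p\Xi,c_p\Theta\xi\rangle\simeq\;&\sum_pp^2\langle c_p\Xi,c_p\xi\rangle+N^{-1/2}\sum_pp^2\langle\Xi,a_p^*[c_p,A]\xi\rangle\\
&+\frac1{2\sqrt N}\int g(x-y)\langle\Xi,a_y[c_x,A]\xi\rangle .
\end{split}
\end{equation}
In the last term we write
\[
a_y[c_x,A]=[c_y,[c_x,A]]+[c_x,A]c_y+d_y[c_x,A].
\]
Integrated against $g(x-y)$, the double commutator is translation invariant and linear in creation and annihilation operators, so it vanishes. The other two contributions are negligible by \eqref{eq:comm} and $\|g\|_1\le C$.

The operator $\sum_pp^2a_p^*[c_p,A]$ is obtained from $A$ by multiplying each coefficient by the sum of the squares of the created momenta. We use $2p^2\eta_p=-g_p$, the symmetry of $A_2$ in $p$ and $q$, and $c_q+\eta_qa_{-q}^*=a_q$. This gives
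\begin{equation}\label{eq:KA}
\sum_pp^2a_p^*[c_p,A]=-\int g(x-y)\,a_x^*a_y^*a_x+\sum_{p,q}q^2\eta_p\,a_p^*a_{q-p}^*c_q+\sum_p|p|\,\eta_p\,a_p^*L_p,
\end{equation}
where
\[
L_p=-2\sum_q\frac{p\cdot q}{|p|}\,a_{q-p}^*c_q+\one_{|p|>N}\sum_q\big(1+\one_{|q|\le N}\big)\frac{p\cdot q}{|p|}\,\eta_q\,a_q^*a_{-p-q}^* .
\]
Here $A_3$ has cancelled the coefficients $p\cdot q\,\eta_p\eta_q$ produced by $A_2$ in the region $|p|,|q|\le N$.

The first term in \eqref{eq:KA} cancels the last term in \eqref{eq:pot}. The second term has norm $O(\zeta^2)$ on $\xi$, by \eqref{eq:cb}. For the third term, let $m_p=1+N\one_{|p|>N}$. From $|\eta_p|\le C/p^2$ and $\sum_qq^2\eta_q^2\le CN$, we have
\[
\sum_p(\eta_p^2+p^2\eta_p^4)\,m_p\le C,\qquad\|L_p\xi\|^2\le C\zeta^2m_p,\qquad\sum_pm_p^{-1}\|a_{-p}L_p\xi\|^2\le C\zeta^3 .
\]
For the last bound, note that $a_{-p}$ commutes with $a_{q-p}^*$, $a_q^*$ and $a_{-p-q}^*$ in the two sums defining $L_p$, because all momenta are non-zero. Writing $a_p^*=c_p^*+\eta_pa_{-p}$, we obtain
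\[
\Big|\sum_p|p|\eta_p\langle\Xi,a_p^*L_p\xi\rangle\Big|\le\sum_p|p\eta_p|\,\|c_p\Xi\|\,\|L_p\xi\|+\|\Xi\|\sum_p|p|\eta_p^2\|a_{-p}L_p\xi\|\le C\zeta^2\|\Xi\|_1 .
\]

\subsection{Proof of Proposition \ref{prop:test}}

In the terms of \eqref{eq:g} outside the two squares, we may replace $\Theta\xi$ by $\xi$. Adding them to \eqref{eq:pot} and \eqref{eq:kin}, we arrive at
\[
\fg(\Xi,\Theta\xi)\simeq\sum_pp^2\langle c_p\Xi,c_p\xi\rangle+\sum_p(g_p-p^2\eta_p^2)\langle a_p\Xi,a_p\xi\rangle=\langle\Xi,\bH_N\xi\rangle .
\]
This is \eqref{eq:test}.

It remains to prove the second bound in \eqref{eq:norms}. Its potential part follows from \eqref{eq:order}, \eqref{eq:comm} and $\|v\|_1\|\eta\|_\infty^2\le CN$. For its kinetic part we use \eqref{eq:comm} and
\[
\sum_pp^2\|[c_p,A]\xi\|^2\le C\|\nabla\eta\|_2^2\,\|(\cN+1)\xi\|^2+C\sum_qq^2\|(\cN+1)^{1/2}c_q\xi\|^2,
\]
which is read off from the coefficients of $A$. \qed

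\appendix

\section{Properties of the scattering function}\label{app:scat}

\begin{proof}[Proof of Lemma \ref{lm:scat}]
As in the proof of Lemma \ref{lm:coer}, $\lambda_2>1$ implies $-2\Delta+V\ge c(-\Delta+|V|)$ on even functions. Hence $\int(2|\nabla w|^2+V|1-w|^2)$ has a unique minimizer among even $w\in\dot H^1(\bR^3)$. The function $f=1-w$ is non-negative, since $|f|$ has the same energy. It solves
\[
f=1-\frac1{8\pi|x|}*(Vf)\le1+\frac1{8\pi|x|}*(V_-f).
\]
We have $V_-\in L^1\cap L^2$ and $w\in L^6$, so two applications of this inequality show that $f$ is bounded. By \eqref{eq:V}, $|f-1|\le C/|x|$ and $|\nabla f|\le C/|x|^2$ for large $|x|$.

Let $g^\infty(x)=N^3(Vf)(Nx)$. On the cube, $g=g^\infty+O(N^{-3/2})$. For $|x|\ge C/N$, we have $|g^\infty(x)|\le CN^{-3/2}|x|^{-9/2}$. Since $g^\infty$ is even,
\[
|g_p-8\pi\fa|\le CN^{-3/2}+\int_{\bR^3}|g^\infty(x)|\min\{2,p^2x^2\}\,dx,
\]
which gives the bound on $g_p$.

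Next, $N(F-1)=-(8\pi|x|)^{-1}*g^\infty$. On the cube we therefore have
\[
r(x)=\frac12\int_{|y|\le1/8}\Big[G(x-y)-\frac1{4\pi|x-y|}\Big]g^\infty(y)\,dy+O(N^{-3/2}),
\]
and the gradient of the remainder is also $O(N^{-3/2})$. The bracket is smooth in this region. Thus $r$ and $\nabla r$ are bounded, and
\[
r(x)=4\pi\fa G_0+O(|x|^2+N^{-3/2}).
\]
The bounds on $\eta=N(F-1)-r$ now follow from those on $f$ and from $\nabla f\in L^2$. Finally, $\int|x|^2|g|\le CN^{-3/2}$, so that
\[
Ne=8\pi\fa-32\pi^2\fa^2G_0/N+O(N^{-3/2}).
\]
This proves the formula for $E_N^0$.
\end{proof}

\section{Potentials below the binding threshold}\label{app:ex}

Suppose that $V_+\ge c>0$ near the origin and that $V_-\le C(1+|x|)^{-9/2}$. We check that $\lambda_*>0$, using the cell method as in \cite{LSSY,Lee,Yin}.

Let $E(n,\ell)$ be the Neumann ground state energy of $n$ particles with interaction $V_+$ in a cube of side $\ell$. For $\ell$ bounded away from zero, Dyson's lemma and the Poincar\'e inequality give $E(2,\ell)\ge c\ell^{-3}$. By superadditivity, $E(n,\ell)\ge c(n-1)\ell^{-3}$. We subdivide the cube into a number of cells comparable to $n$, but at most $n/2$. If $n\ge C\ell^3$, we use cells smaller than the core instead. This improves the bound to $E(n,\ell)\ge cn(n-1)\ell^{-3}$. Averaging over translations of a grid in $\bR^3$, we obtain, for $\ell\ge1$,
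\[
\sum_{i<j}\one(|x_i-x_j|\le\ell)\le C\ell^3\Big[\sum_j-\Delta_{x_j}+\sum_{i<j}V_+(x_i-x_j)\Big].
\]
Multiplying by $\ell^{-9/2}$ and summing over dyadic $\ell$ proves \eqref{eq:nb} for all $n$ and small $\lambda>0$.

\end{document}
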